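\documentclass[12pt]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{Mthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\disk{\mathbb{D}}
\def\Pc{\mathcal{P}}
\def\0{\varnothing}
\def\sm{\setminus}
\def\ol{\overline}
\def\eps{\varepsilon}
\def\ta{\theta}
\def\al{\alpha}
\def\la{\lambda}
\def\La{\Lambda}
\def\si{\sigma}
\def\vp{\varphi}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\bd{\mathrm{Bd}}
\def\imp{\mathrm{Imp}}
\def\zak{\mathrm{Zak}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\diam{\operatorname{diam}}
\def\dist{\operatorname{dist}}

\begin{document}

\title{On prime end impressions of complex polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

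\begin{abstract}
For every complex polynomial with connected Julia set, the external angles whose impression is not a point form a set of Hausdorff dimension less than one. Nothing is assumed about periodic or critical points. In particular, the Julia set of a polynomial is never an indecomposable continuum, which answers a question of Mayer and Rogers. The main step is a way to cut Julia sets that have no periodic cutpoints.
\end{abstract}

\maketitle

\section{Introduction}

Much of polynomial dynamics is built on pairs of external rays that land at a common periodic point. Such pairs give puzzles, laminations and renormalizations, including the critical renormalization of Blokh, Ha\"issinsky, Oversteegen and Timorin \cite{bhot}. Cutting along all of them leads to polynomials without periodic cutpoints, and there the process stops. If such a polynomial has a Cremer or Siegel point, then no periodic ray pair is left to cut along, and little is known about its Julia set. To our knowledge, it had not even been excluded that every prime end impression is the whole Julia set. In this paper, we show that every connected polynomial Julia set can be cut, provided that a cut may contain a continuum in place of a point.

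We first fix the terminology and state the result. Three applications follow.

Let $P$ be a monic polynomial of degree $d>1$ with connected filled Julia set $K_P$ and Julia set $J_P$. Let $\psi_P:\C\sm\ol\disk\to\C\sm K_P$ be the conformal isomorphism tangent to the identity at infinity. The \emph{impression} $\imp(\ta)$ of an angle $\ta\in\R/\Z$ is the set of all limit values of $\psi_P(w)$ as $w\to e^{2\pi i\ta}$. It is a subcontinuum of $J_P$. It is a point exactly when $\psi_P$ extends continuously to $e^{2\pi i\ta}$.

\begin{Mthm}
Let $P$ be a polynomial of degree greater than one with connected Julia set. Then $\imp(\ta)$ is a point for all $\ta$ outside a set of Hausdorff dimension less than one.
\end{Mthm}

Almost every radius has a limit under any conformal map. The Main Theorem concerns unrestricted limits, and for a general conformal map these need not exist at any boundary point. The theorem applies to Cremer, Siegel and infinitely renormalizable polynomials of all degrees. The one recent result that the proof depends on is the pseudo-Siegel bound of Dudko, Luo and Zhang \cite{dlz}, stated below as Theorem \ref{t:dlz}.

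\subsection{Indecomposable continua}
A continuum is \emph{indecomposable} if it is not the union of two proper subcontinua. Equivalently, all its proper subcontinua are nowhere dense in it. Mayer and Rogers \cite{mr93} asked whether a polynomial Julia set can be indecomposable. They and Childers \cite{mr93,cmr06} characterized this possibility in terms of impressions. We show that it does not occur.

\begin{cor}\label{c:dec}
A connected polynomial Julia set has arbitrarily small subcontinua with nonempty interior in it. In particular, it is not indecomposable.
\end{cor}

\subsection{Cremer points}
Blokh and Oversteegen \cite{bo09} studied polynomials with a Cremer fixed point and without biaccessible repelling or parabolic periodic points. They divided the Julia sets of these polynomials into \emph{solar} ones and \emph{red dwarfs}. In a red dwarf, every impression contains the Cremer point. Quadratic solar examples were found in \cite{bbco10}. The next corollary excludes red dwarfs in every degree.

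\begin{cor}\label{c:dwarf}
If $J_P$ is connected and $z\in J_P$, then the angles $\ta$ with $z\in\imp(\ta)$ form a set of measure zero.
\end{cor}

\subsection{Planar fibers}
Corollary 1.1 of \cite{bhot} identifies a non-degenerate periodic planar fiber with the filled Julia set of a polynomial without valuable cutpoints, under a restriction on parabolic points. Corollary \ref{c:dec} gives information about the outcome of this renormalization.

\begin{cor}\label{c:fib}
Let $F$ be a periodic planar fiber of $P$ such that $Y=F\cap K_P$ is not a point and satisfies the assumptions of \cite[Corollary 1.1]{bhot}. Then $\bd(Y)$ is not indecomposable.
\end{cor}

\section{Preliminaries}\label{s:prelim}

Unless stated otherwise, $P$ is monic of degree $d>1$, and $K_P$ is connected. We use the standard facts of \cite{mil} and \cite{pom} freely.

\subsection{Rays and hulls}
Write $\si(\ta)=d\ta$, and let $R_P(\ta)=\psi_P(\{re^{2\pi i\ta}\mid r>1\})$ be the external ray of argument $\ta$. Then $P(R_P(\ta))=R_P(\si(\ta))$. Every repelling periodic point is the landing point of a periodic ray. Hence rays also land at all its iterated preimages.

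The \emph{hull} of a continuum $X\subset\C$ is the union of $X$ and its bounded complementary components. A continuum is \emph{full} if it equals its hull. A full continuum has arbitrarily tight Jordan neighborhoods. If $X\subset K_P$, then the bounded complementary components of $X$ lie in the interior of $K_P$.

\begin{lem}\label{l:onto}
Let $f$ be a continuous open map from a compact metric space to a continuum $X$. Then $f$ maps every component onto $X$. In particular, if $X\subset\C$ is a continuum, then $P^n$ maps every component of $P^{-n}(X)$ onto $X$.
\end{lem}

\begin{proof}
A nonempty clopen set has clopen image, so it maps onto $X$. A component is the intersection of a decreasing sequence of clopen sets.
\end{proof}

\subsection{Pullbacks}
Let $\Pi_N$ be the set of points $P^n(c)$, where $c$ is critical and $1\le n\le N$. Set $\Pi=\bigcup_N\Pi_N$. The set $\Pi$ does not change when $P$ is replaced with an iterate.

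Let $U$ be a Jordan domain. A \emph{pullback} of $U$ of \emph{order} $n$ is a component $W$ of $P^{-n}(U)$. It is \emph{univalent} if $P^n:W\to U$ is a conformal isomorphism; the inverse map is then denoted by $g_W$. A pullback $W$ of positive order is \emph{first critical} if it contains a critical point of $P$ and $P(W)$ is univalent. The following count goes back to Lyubich \cite{lyu83}.

\begin{lem}\label{l:pull}
Suppose that $U\cap\Pi_N=\0$. Let $z\in U$, and let $X\subset U$ be compact.
\begin{enumerate}
\item A pullback $W$ of order $n$ is univalent unless one of $W$, $P(W)$, \dots, $P^{n-1}(W)$ is first critical.
\item The first critical pullbacks of order $j$ together contain at most $d^2$ points of $P^{-j}(z)$. There are no such pullbacks for $j\le N$.
\item There is a constant $A=A(U,X)$ such that, for all $n$ and $\eps>0$, at most $A\eps^{-2}$ univalent pullbacks $W$ of order $n$ satisfy $\diam g_W(X)>\eps$.
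\end{enumerate}
\end{lem}

\begin{proof}
A component of the preimage of a Jordan domain that contains no critical points is mapped conformally. This gives (1). There are at most $d-1$ first critical pullbacks of order $j$, and each has degree at most $d$ over $U$. If one exists, then $U$ meets $\Pi_j$. This gives (2). The pullbacks of order $n$ are disjoint and lie in a disk independent of $n$. By the Koebe theorem, the area of a univalent pullback $W$ is at least a constant times $(\diam g_W(X))^2$. This gives (3).
\end{proof}

\subsection{Bounded Fatou components}
We need three theorems on boundaries of Fatou components.

\begin{thm}[Roesch--Yin \cite{ry22}]\label{t:ry}
A bounded Fatou component of a polynomial that lies in an attracting or parabolic basin is a Jordan domain.
\end{thm}

Fix $d\ge3$. For an irrational $\al$, let $\Pc(\al)$ be the space of polynomials
$$
Q(z)=e^{2\pi i\al}z+a_2z^2+\dots+a_{d-1}z^{d-1}+z^d .
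$$
If $\al$ has bounded type, then $Q$ has a Siegel disk $Z_Q$ around $0$.

\begin{thm}[Shishikura, Zhang \cite{zha11}]\label{t:zhang}
Let $\al$ have bounded type. There is $\kappa=\kappa(d,\al)$ such that, for all $Q\in\Pc(\al)$, the disk $Z_Q$ is a $\kappa$-quasi-disk with a critical point of $Q$ on its boundary.
\end{thm}

Let $\zak(\al)$ consist of those $Q\in\Pc(\al)$ whose critical points \emph{all} lie on $\bd(Z_Q)$. Call $\al$ \emph{noble} if all but finitely many of its partial quotients equal $1$. Noble numbers are dense.

\begin{thm}[Dudko--Luo--Zhang {\cite[Theorem A]{dlz}}]\label{t:dlz}
There is $\kappa=\kappa(d)$ with the following property. If $\al$ is noble and $Q\in\zak(\al)$, then $\ol Z_Q$ lies in a closed $\kappa$-quasi-disk $\widehat Z_Q$ on which $Q$ is injective.

Moreover, suppose that $\al_n$ are noble, that $Q_n\in\zak(\al_n)$ converge to $Q\in\Pc(\al)$ with $\al$ irrational, and that $\ol Z_{Q_n}$ converge to $H$ in the Hausdorff metric. Then $Q:H\to H$ is a homeomorphism.
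\end{thm}

The set $H$ is called the \emph{Mother Hedgehog} of $Q$.

\section{Thick cuts}\label{s:cuts}

In this section, we state the structural result behind the Main Theorem and dispose of its easy cases.

\subsection{Disjoint families of cuts}

\begin{dfn}[Thick cut]
A \emph{thick cut} is a set $\Gamma=R\cup Y\cup R'$, where $Y\subset K_P$ is a full continuum, possibly a point, and $R\ne R'$ are external rays that land at points of $Y$.
\end{dfn}

The curve $R\cup\{\infty\}\cup R'$ is a properly embedded line in the topological disk $\ol\C\sm Y$. Thus $\C\sm\Gamma$ has exactly two components, the \emph{sides} of $\Gamma$. The arguments of $R$ and $R'$ divide $\R/\Z$ into two open arcs, and the rays from different arcs lie on different sides. In particular, both sides are unbounded.

\begin{thm}\label{t:cuts}
Every polynomial with connected Julia set has arbitrarily large finite families of pairwise disjoint thick cuts.
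\end{thm}

It is enough to find many disjoint continua in $K_P$, on each of which two rays land. Indeed, each of them meets $J_P$, so it does not lie in a bounded complementary component of another. Hence their hulls are disjoint too.

\begin{prop}\label{p:easy}
Theorem \ref{t:cuts} holds if all fixed points of $P$ are repelling, or if $P$ has an attracting or parabolic cycle.
\end{prop}

\begin{proof}
In the first case, there are $d$ distinct fixed points but only $d-1$ fixed rays. So some fixed point is the landing point of a non-fixed ray, and also of the image of this ray. At least two rays land at each of its infinitely many iterated preimages.

In the second case, let $U$ be a bounded periodic component of the basin. By Theorem \ref{t:ry}, the first return map acts on the Jordan curve $\bd(U)$ as a covering of degree at least two. So $\bd(U)$ contains infinitely many periodic points, and all but finitely many are repelling. Join any even number of repelling ones in pairs by disjoint arcs in $\ol U$.
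\end{proof}

In the remaining case, $P$ has an irrationally neutral fixed point and no attracting or parabolic cycles.

\subsection{Analogs and extensions}
For neutral quadratic polynomials, Dudko and Lyubich \cite{dl22} constructed the Mother Hedgehog, and Dudko and Lim \cite{dlim} obtained uniform bounds for its iterated preimages. In degree two, these results give much finer information than we use. In higher degree, the existence of Mother Hedgehogs is stated as a conjecture in \cite{dlz}, and is proved there for the limits appearing in Theorem \ref{t:dlz}. We need a weak form of it for all polynomials. We get it by moving in the parameter space until all critical points reach the Siegel disk. This use of the maximum principle is due to Shishikura and Zhang (see \cite{zha11}), and Buff, Ch\'eritat and Roesch \cite{bcr} applied it to conformal radii.

Our thick cuts are made of chains of preimages of a hedgehog. These resemble the bubble rays of Petersen \cite{pet96}, and they are indexed like the geometric coding trees of Przytycki \cite{prz86}. We have no estimate valid for all chains. Instead, we show that some chains converge, by the method of counting words with forbidden subwords (see, e.g., Rosenfeld \cite{ros20}).

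We expect the exceptional set in the Main Theorem to have dimension zero, but we do not prove this. Nor do we treat rational maps, for which the analog of Corollary \ref{c:dec} would imply Makienko's conjecture \cite{cmmr09}.

\subsection{Plan of the paper}
In Section \ref{s:hedge}, we find an invariant continuum that contains a critical point and on which $P$ is injective. In Section \ref{s:chains}, we assemble its preimages into thick cuts and finish the proof of Theorem \ref{t:cuts}. Section \ref{s:proof} derives the Main Theorem and the corollaries.

\section{Hedgehogs}\label{s:hedge}

Throughout this section, $d\ge3$.

\subsection{A maximum principle}
Fix $\al$ of bounded type, and set $\la=e^{2\pi i\al}$. We mark the critical points of $Q\in\Pc(\al)$. Thus $\Pc(\al)$ is replaced with the smooth irreducible variety of dimension $d-2$ formed by all $\mathbf c=(c_1,\dots,c_{d-1})$ with $d\prod(-c_i)=\la$.

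Let $\vp_Q:\disk\to Z_Q$ be a Riemann map with $\vp_Q(0)=0$. It is unique up to rotation, and it conjugates $\zeta\mapsto\la\zeta$ to $Q$. Set $r(Q)=|\vp_Q'(0)|$. By the Koebe theorem, $r(Q)\le4\min|c_i|$. Therefore, $r(Q)\le4$, and $r(Q)\to0$ as $\|\mathbf c\|\to\infty$.

\begin{lem}\label{l:cont}
If $Q_k\to Q$ in $\Pc(\al)$, then $\vp_{Q_k}\to\vp_Q$ uniformly on $\ol\disk$, up to rotations.
\end{lem}

\begin{proof}
The domains $Z_{Q_k}$ are uniformly bounded uniform quasi-disks. By Siegel's theorem, they contain a fixed disk around $0$. Hence the maps $\vp_{Q_k}$ are equicontinuous on $\ol\disk$. Any limit maps $\disk$ conformally onto a rotation domain of $Q$ with a critical point on the boundary. This domain must be $Z_Q$.
\end{proof}

\begin{lem}\label{l:motion}
Let $Q_t$, $t\in\disk$, be a holomorphic family in $\Pc(\al)$ with a marked critical point $c_t$. Suppose that $c_0\in\bd(Z_{Q_0})$ and that $c_t$ has an infinite orbit for every $t$. Then the maps $\vp_{Q_t}$ can be chosen so that $\vp_{Q_t}(\zeta)$ is holomorphic in $(t,\zeta)$.
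\end{lem}

\begin{proof}
The points $0$ and $Q_t^n(c_t)$, $n\ge0$, never collide. By the $\la$-lemma \cite{mss}, their motion extends to a holomorphic motion of $\{0\}\cup\bd(Z_{Q_0})$ that commutes with the dynamics. The image of $\bd(Z_{Q_0})$ is a Jordan curve around $0$, and $Q_t$ maps it homeomorphically onto itself. So this curve bounds a rotation domain. Since the curve contains $c_t$, the domain is $Z_{Q_t}$.

Normalize by $\vp_{Q_t}(1)=c_t$. Then $\vp_{Q_t}(\la^n)=Q_t^n(c_t)$. Hence the boundary values of $\vp_{Q_t}$ are given by the motion and are holomorphic in $t$. Now use the Cauchy formula.
\end{proof}

Consider the polynomial in two variables
$$
D_Q(x,y)=\frac{Q(x)-Q(y)}{x-y}.
$$
It does not vanish on $Z_Q\times Z_Q$. On this set, define $L_Q=-\log(D_Q/\la)$, with the branch fixed by $L_Q(0,0)=0$.

\begin{prop}\label{p:max}
Let $h$ be harmonic near the closure of the set of all values of all $L_Q$, $Q\in\Pc(\al)$. Let $\tau\ge0$ and $m\in\R$. If the inequality
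$$
h(L_Q(x,y))+\tau\log|x-y|\le m\qquad(x,y\in Z_Q)
$$
holds for all $Q\in\zak(\al)$, then it holds for all $Q\in\Pc(\al)$. (For $\tau=0$, the second term is omitted.)
\end{prop}

\begin{proof}
Fix $s\in(0,1)$. Let $\Psi(Q)$ be the maximum of the left-hand side over $x,y\in\vp_Q(\{|\zeta|\le s\})$. It suffices to prove that $\Psi\le m$. The function $\Psi$ is continuous by Lemma \ref{l:cont}. It is bounded above, because
$$
D_Q(\vp_Q(\zeta),\vp_Q(\zeta'))=\frac{\vp_Q(\la\zeta)-\vp_Q(\la\zeta')}{\vp_Q(\zeta)-\vp_Q(\zeta')}
$$
and normalized univalent functions form a compact family. Along any family as in Lemma \ref{l:motion}, the function $\Psi$ is subharmonic, and $\log r$ is harmonic.

Suppose that $\Psi>m$ somewhere. For small $\eta>0$, the function $\Psi_1=\Psi+\eta\log(r/4)$ also exceeds $m$ somewhere. It is at most $m$ on $\zak(\al)$, and the set $\{\Psi_1\ge m\}$ is compact. For small $\eta'>0$, the maximum of $\Psi_1+2\eta'\|\mathbf c\|^2$ on this set is attained at a point $\mathbf c^0$ where $\Psi_1>m$. Thus $\mathbf c^0\notin\zak(\al)$, and
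$$
\Phi=\Psi_1+2\eta'\|\mathbf c\|^2-\eta'\|\mathbf c-\mathbf c^0\|^2
$$
has a strict local maximum at $\mathbf c^0$. Along any non-constant family as in Lemma \ref{l:motion}, the function $\Phi$ is subharmonic and nowhere locally constant. So it has no local maximum along such a family.

Let $I$ be the set of marked critical points that lie on the boundary of the Siegel disk at the parameter $\mathbf c^0$. Then $|I|\le d-2$. By Lemma \ref{l:cont}, there is a closed ball $B$ around $\mathbf c^0$ on which the other critical points stay off this boundary. We may assume that the open set
$$
O=\{\mathbf c\in B\mid\Phi(\mathbf c)>\max\nolimits_{\bd(B)}\Phi\}
$$
contains $\mathbf c^0$.

Choose $j\ge0$ maximal such that there is an irreducible algebraic set $V$ with the following properties: $V$ meets $O$, its dimension is at least $d-2-j$, and $j$ of the critical points from $I$ have finite orbits throughout $V$. The value $j=0$ qualifies. Let $\mathbf c^1\in O$ maximize $\Phi$ on $V\cap B$. By Theorem \ref{t:zhang}, some critical point $c$ from $I$ lies on the boundary of the Siegel disk at $\mathbf c^1$. Its orbit is infinite, so it is not among the $j$ critical points above. Hence $j\le|I|-1\le d-3$, and $\dim V\ge1$.

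Suppose that $c$ has a finite orbit at some point of $V\cap O$. The corresponding relation $Q^k(c)=Q^l(c)$ defines a subset of $V$ with a component of codimension at most one through this point. This contradicts the maximality of $j$. Therefore, Lemma \ref{l:motion} applies to a non-constant holomorphic disk in $V\cap O$ centered at $\mathbf c^1$. On this disk, $\Phi$ has a maximum at the center, a contradiction.
\end{proof}

\subsection{Injectivity in the limit}
Now let $\al$ be any irrational number, and fix noble numbers $\al_n\to\al$. For $Q\in\zak(\al_n)$, the set $K_Q$ is a continuum of capacity one containing $0$. So $\diam K_Q\le4$, and all these polynomials form a precompact family. Together with the second part of Theorem \ref{t:dlz}, this gives the following statement.

\begin{lem}\label{l:mod}
For every $\eps>0$, there is $M$ such that the following holds for all large $n$. If $Q\in\zak(\al_n)$ and $x,y\in Z_Q$ satisfy $|x-y|\ge\eps$, then $\Re L_Q(x,y)\le M$.
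\end{lem}

We have no control over how $M$ depends on $\eps$, so Proposition \ref{p:max} does not apply to this statement directly. The remedy is to bound the argument of $D_Q$.

\begin{lem}\label{l:sector}
There are constants $A,B>0$ such that the following holds for all large $n$. For every $Q\in\Pc(\al_n)$, the function $\La=L_Q+B$ satisfies
$$
\Re\La\ge1,\qquad|\Im\La|\le A\Re\La .
$$
\end{lem}

\begin{proof}
These are three linear inequalities. By Proposition \ref{p:max}, we may assume that $Q\in\zak(\al_n)$. Below, $C$ denotes constants independent of $n$ and $Q$.

The interior of the quasi-disk $\widehat Z_Q$ is a uniform domain \cite{ms79}. That is, $0$ and any $x\in Z_Q$ are joined in it by an arc $\gamma$ of length $\ell\le C|x|$ such that, in the arc length parameter,
$$
\dist(\gamma(t),\bd(\widehat Z_Q))\ge\min(t,\ell-t)/C .
$$
Take $w\in K_Q\sm\widehat Z_Q$. On the first half of $\gamma$, we have $|\gamma(t)-w|\ge\max(|w|-t,\,t/C)$, and a similar bound holds on the second half. Integrating $|dz|/|z-w|$ along $\gamma$ gives
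\begin{equation}\label{e:spiral}
\Bigl|\Im\log\frac{x-w}{0-w}\Bigr|\le C\Bigl(\log\frac8{|x-w|}+\log\frac8{|w|}\Bigr),
\end{equation}
where the branch is continuous for $x\in\widehat Z_Q$ and vanishes at $x=0$.

For $y\in Z_Q$, write $D_Q(x,y)=\prod_{i=1}^{d-1}(x-y_i)$. The points $y_i$ are the other preimages of $Q(y)$, so they lie in $K_Q\sm\widehat Z_Q$. In particular, $\Re L_Q\ge-(d-1)\log4$. Summing \eqref{e:spiral} over $w=y_i$, we get
\begin{equation}\label{e:sum}
|\Im L_Q(x,y)-\Im L_Q(0,y)|\le C\bigl(C+\Re L_Q(x,y)+\Re L_Q(0,y)\bigr).
\end{equation}
The function $\Re L_Q(0,y)=\log|y/Q(y)|$ is uniformly bounded above: by precompactness for small $y$, and by Lemma \ref{l:mod} for the other $y$. Apply \eqref{e:sum} to the pair $(y,0)$ and use the symmetry of $L_Q$. We see that $\Im L_Q(0,y)$ is uniformly bounded too. Now \eqref{e:sum} yields the claim.
\end{proof}

The next proof is a version of the Paley--Zygmund argument. A holomorphic function with values in a proper sector of the right half-plane cannot owe a large mean value to a very small set.

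\begin{thm}\label{t:inj}
Let $P\in\Pc(\al)$, where $\al$ is irrational. There is a continuum $H_0\subset K_P$ that contains a critical point and is mapped by $P$ homeomorphically onto itself.
\end{thm}

\begin{proof}
Choose $P_n\in\Pc(\al_n)$ converging to $P$. After passing to a subsequence, the sets $\ol Z_{P_n}$ converge to a continuum $H_0$. Clearly, $P(H_0)=H_0$, so $H_0\subset K_P$. By Theorem \ref{t:zhang}, the set $H_0$ contains a critical point. It remains to prove that $P$ is injective on $H_0$.

Take $A$, $B$, $\La$ from Lemma \ref{l:sector}. Choose $p>1$ with $p\arctan A<\pi/2$. Then, for some constants $k_1,k_2>0$,
$$
k_1(\Re\La)^p\le\Re(\La^p)\le k_2(\Re\La)^p .
$$
Set $a=k_2+1$ and $b=\max_{t\ge0}(at-k_1t^p)>0$. For $T>0$, consider the function
$$
h_T=a\,\frac{\Re\La}{T}-\frac{\Re(\La^p)}{T^p},
$$
which is harmonic in the half-plane $\Re\La>0$. On the sector of Lemma \ref{l:sector}, we have $h_T\le b$ and $h_T\le a\Re\La/T$. Also, $h_T\ge1$ at the points of this sector where $\Re\La=T$.

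Fix $\eps\in(0,1)$. By Lemma \ref{l:mod}, there is $M>0$ such that, for large $n$ and $Q\in\zak(\al_n)$, the inequality $|x-y|\ge\eps$ implies $\Re\La\le M$. Set $\tau=b/\log(4/\eps)$. For such $Q$ and every $T\ge2aM$, we claim that
\begin{equation}\label{e:pz}
h_T+\tau\log\frac{|x-y|}4\le\frac12\qquad(x,y\in Z_Q).
\end{equation}
Indeed, if $|x-y|\ge\eps$, then the first term is at most $1/2$ and the second is at most $0$. Otherwise, the first term is at most $b$ and the second is at most $-b$.

By Proposition \ref{p:max}, inequality \eqref{e:pz} holds for all $Q\in\Pc(\al_n)$. Given $x,y\in Z_Q$ with $\Re\La(x,y)\ge2aM$, apply it with $T=\Re\La(x,y)$. We obtain
\begin{equation}\label{e:close}
|x-y|\le4(\eps/4)^{1/(2b)}.
\end{equation}

Suppose that $x\ne y$ are points of $H_0$ with $P(x)=P(y)$. Approximate them by $x_n,y_n\in Z_{P_n}$. Then $D_{P_n}(x_n,y_n)\to0$, so $\Re\La(x_n,y_n)\to\infty$. Thus \eqref{e:close} holds for $x$ and $y$ with every $\eps$, a contradiction.
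\end{proof}

\begin{prop}\label{p:H}
In Theorem \ref{t:inj}, suppose that $P$ has no attracting or parabolic cycles. Then $H=H_0\cap J_P$ is a continuum, it contains a critical point, and $P:H\to H$ is a homeomorphism.
\end{prop}

\begin{proof}
Take $x\in H_0\sm J_P$. By Sullivan's theorem, the orbit of $x$ enters a cycle of Siegel disks. Its limit set is a cycle of invariant circles, or the cycle of centers. This set lies in $H_0$, maps onto itself, and contains an iterated image of $x$. By injectivity, it contains $x$. So $H_0$ meets only periodic Siegel disks, and a critical point $c\in H_0$ lies in $J_P$.

Suppose that $H_0$ meets a periodic Siegel disk $S$. Since $H_0$ is connected and $c\notin S$, it meets, and hence contains, every invariant circle near $\bd(S)$. So $\bd(S)\subset H$. There are finitely many such disks, and each has connected boundary. Therefore, a separation of $H$ would extend to a separation of $H_0$. The last claim holds because $J_P$ is completely invariant.
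\end{proof}

\section{Chains}\label{s:chains}

In this section, $P$ has an irrationally neutral fixed point and no attracting or parabolic cycles. In particular, no critical point is periodic. Passing to an iterate or to an affine conjugate does not affect Theorem \ref{t:cuts}. So we may assume that $d\ge3$ and $P\in\Pc(\al)$. Let $H$ be as in Proposition \ref{p:H}, and let $c\in H$ be a critical point.

Only finitely many bounded Fatou components $S$ meet $\Pi$. Choose a point $b_S\in\bd(S)$ for each of them. Let $\Pi^+$ be the union of $\Pi$ and the forward orbits of all $b_S$. Let $F_N$ be the finite set formed by $\Pi_N\cap J_P$ and all $b_S$.

\begin{lem}\label{l:nbhd}
A continuum $X\subset J_P\sm F_N$ has a Jordan neighborhood disjoint from $\Pi_N$.
\end{lem}

\begin{proof}
A bounded complementary component of $X$ is a Fatou component $S$ with $\bd(S)\subset X$. It misses $\Pi$, since otherwise $b_S\in X$. Thus the hull of $X$ is disjoint from $\Pi_N$.
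\end{proof}

\subsection{The first link}

\begin{prop}\label{p:link}
There are an integer $q\ge1$ and a continuum $C\subset J_P\sm\Pi^+$ that contains a point $z_\0$ and two distinct points $z_1,z_2\in P^{-q}(z_\0)$.
\end{prop}

\begin{proof}
Let $h:H\to H$ be the inverse of $P|_H$, and let $H^*$ be the closure of $P^{-1}(H)\sm H$. Suppose that points $y_k\in P^{-1}(H)\sm H$ converge to $y\in H$. Then $h(P(y_k))\to y$ too, and $h(P(y_k))\ne y_k$. So $y$ is critical. Conversely, let $y\in H$ be critical. Every point of $H\sm\{P(y)\}$ close to $P(y)$ has at least two preimages close to $y$, and at most one of them is in $H$. Since $H$ is a non-degenerate continuum, $y\in H^*$.

Thus $H\cap H^*$ is the set of critical points in $H$. The same argument shows that $P:H^*\to H$ is open at these points, and it is clearly open at the others. Let $E$ be the component of $H^*$ containing $c$. By Lemma \ref{l:onto}, we have $P(E)=H$.

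Any orbit visits $E$ only finitely many times. Indeed, after one visit it stays in $H$, where it can meet $E$ only at critical points, each at most once.

The points $c_j=h^j(c)$, $j\ge0$, are distinct. Let $E_a$ be the component of $P^{-a}(E)$ containing $c_a$. The set $\Pi^+$ is a finite union of forward orbits, so we can fix $a$ with $E_a\cap\Pi^+=\0$. The set $E_a\cap H$ is finite, as it lies in $h^a(E\cap H)$.

Set $z_\0=c_a$. Since $P^{a+1}(E_a)=H$, there are points $x_j\in E_a$ with $P^{a+1}(x_j)=c_j$. They are distinct, and $P^{j+1}(x_j)=z_\0$ for $j\ge a$. Choose $j\ge a$ with $x_j\notin H$, and set
$$
x=x_j,\qquad x'=x_{j+a+1},\qquad p=j+1,\qquad p'=p+a+1 .
$$
Then $P^p(x)=P^{p'}(x')=z_\0$. Let $E'$ be the component of $P^{-p}(E_a)$ containing $x$, and let $E''$ be the component of $P^{-p'}(E_a)$ containing $x'$. The continuum $C=E_a\cup E'\cup E''$ misses $\Pi^+$, because $\Pi^+$ is forward invariant.

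By Lemma \ref{l:onto}, there are $z_1\in E'$ and $z_2\in E''$ with $P^p(z_1)=x'$ and $P^{p'}(z_2)=x$. Both are mapped to $z_\0$ by $P^q$, where $q=p+p'$. They are distinct, since $P^{p'}(z_1)=P^{a+1}(x')$ is in $H$, while $P^{p'}(z_2)=x$ is not.
\end{proof}

From now on, we replace $P$ with $P^q$. The symbols $d$, $\Pi_N$ and $F_N$ refer to the new polynomial. We still have $F_N\subset\Pi^+$, and all iterated preimages of $C$ miss $\Pi^+$.

\subsection{Good words}
By Lemma \ref{l:nbhd}, every component of $P^{-n}(C)$ is mapped homeomorphically onto $C$. For finite words $w$ in the letters $1$, $2$, define points $z_w\in P^{-|w|}(z_\0)$ and continua $C_w$ by induction on the length $|w|$:
\begin{itemize}
\item $C_w$ is the component of $P^{-|w|}(C)$ containing $z_w$;
\item $z_{wi}$ is the point of $C_w$ that $P^{|w|}$ maps to $z_i$.
\end{itemize}
Induction on $|w|$ gives $P(z_{iw})=z_w$. Distinct words of the same length give distinct points. Indeed, if $z_{ui}=z_{vj}$ with $|u|=|v|$, then applying $P^{|u|}$ gives $i=j$. Also, $C_u=C_v$, and hence $z_u=z_v$.

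The \emph{chain} $Z(w)$ is the union of the sets $C_u$ over all proper prefixes $u$ of $w$, including the empty one. For nonempty $w$, it is a continuum that contains $z_\0$ and $z_w$.

Set $\beta=3/2$ and $\rho=9/10$, so that $\rho^{-2}<\beta$. Fix $N$ with
\begin{equation}\label{e:N}
d^2\sum_{j>N}\beta^{-j}<\frac18 .
\end{equation}
Let $U\supset C$ be a Jordan domain disjoint from $\Pi_N$, and let $U_w$ be its pullback of order $|w|$ containing $z_w$. Call $w$ \emph{$U$-critical} if $U_w$ is first critical. By Lemma \ref{l:pull}, there are at most $d^2$ such words of each length, and none of length at most $N$. If no suffix of $w$ is $U$-critical, then $U_w$ is univalent.

Take $A=A(U,C)$ from Lemma \ref{l:pull}, and fix $N_1$ with $A\sum_{j>N_1}\rho^{-2j}\beta^{-j}<1/8$. Call $w$ \emph{large} if $|w|>N_1$, the pullback $U_w$ is univalent, and $\diam C_w>\rho^{|w|}$. A word is \emph{forbidden} if it is $U$-critical or large. The number $f_j$ of forbidden words of length $j$ satisfies
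$$
\sum_jf_j\beta^{-j}<\frac14 .
$$
A word is \emph{good} if none of its subwords is forbidden. Let $a_n$ be the number of good words of length $n$, so that $a_0=1$.

\begin{lem}\label{l:growth}
We have $a_{n+1}\ge\beta a_n$ for all $n\ge0$.
\end{lem}

\begin{proof}
Append a letter to a good word of length $n$. If the result is not good, then it is a good word of length $n+1-j$ followed by a forbidden word of length $j$. By induction, $a_{n+1-j}\le\beta^{1-j}a_n$. Therefore,
$$
a_{n+1}\ge2a_n-\sum_jf_j\,a_{n+1-j}\ge(2-\beta/4)\,a_n\ge\beta a_n .\qedhere
$$
\end{proof}

A prefix $u$ of a good word $w$ is good. So $U_u$ is univalent, and $\diam C_u\le\rho^{|u|}$ if $|u|>N_1$. It follows that, for $m>N_1$,
\begin{equation}\label{e:tail}
\text{all links $C_u$ of $Z(w)$ with $|u|\ge m$ lie within $10\rho^m$ of $z_w$.}
\end{equation}

\begin{lem}\label{l:atoms}
There is $\eps>0$ such that, for all large $n$, at most $a_n/4$ good words $w$ of length $n$ satisfy $\dist(z_w,F_N)<2\eps$.
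\end{lem}

\begin{proof}
An orbit passes through each critical point at most once. So the local degrees of all iterates of $P$ are bounded by a constant $D$. Choose $j$ with $|F_N|D\beta^{-j}\le1/4$. Then choose $\eps$ so that $P^j$ is at most $D$-to-one on the $2\eps$-disk around each point of $F_N$.

If $w$ is a good word of length $n\ge j$, then $P^j(z_w)=z_v$ for a good word $v$ of length $n-j$. Hence each of these disks contains at most $Da_{n-j}\le D\beta^{-j}a_n$ of the points $z_w$.
\end{proof}

\subsection{Closing the chains}

\begin{proof}[Proof of Theorem \ref{t:cuts}]
By Proposition \ref{p:easy}, we may assume that we are in the setting of this section. Take $\eps$ from Lemma \ref{l:atoms}, and take $m>N_1$ with $10\rho^m<\eps$. Let $\mathcal G$ be the set of good words $w$ with $|w|\ge m$ and $\dist(z_w,F_N)\ge2\eps$. Define
$$
X=\ol{\bigcup_{w\in\mathcal G}Z(w)} .
$$
This is a subcontinuum of $J_P$ containing $C$. It misses $F_N$. Indeed, there are finitely many links $C_u$ with $|u|<m$, and they miss $\Pi^+$. By \eqref{e:tail}, all other links stay at distance at least $\eps$ from $F_N$.

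By Lemma \ref{l:nbhd}, there are Jordan domains $V'$, $V$ with $X\subset V'\Subset V$ and $V\cap\Pi_N=\0$. Define $V_w$ and $V$-critical words as we did for $U$. By Lemma \ref{l:growth} and \eqref{e:N}, the number of good words of length $n$ with a $V$-critical suffix is at most
$$
\sum_{N<j\le n}d^2a_{n-j}\le a_n/8 .
$$
So, for large $n$, at least $5a_n/8$ words $w\in\mathcal G$ of length $n$ have univalent $V_w$. For each of them, the inverse branch $g_w:V\to V_w$ sends $z_\0$ to $z_w\in X$. By Lemma \ref{l:pull}(3), all but boundedly many of these words satisfy $\diam g_w(\ol{V'})<\dist(X,\bd(V'))$, and hence $g_w(\ol{V'})\subset V'$.

Since $a_n\to\infty$, we can choose two such words $w_1\ne w_2$ of the same length. Write $G_k=g_{w_k}$ for $k=1,2$. The sets $G_1(\ol{V'})$ and $G_2(\ol{V'})$ are disjoint. By the Schwarz lemma, the iterates of $G_k$ converge uniformly on $V'$ to a repelling periodic point $y_k$ of $P$, and $y_1\ne y_2$.

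The chain $Z(w_k)\subset V'$ contains $z_\0$ and $G_k(z_\0)$. Therefore,
$$
Y=\{y_1,y_2\}\cup\bigcup_{j\ge0}G_1^j(Z(w_1))\cup\bigcup_{j\ge0}G_2^j(Z(w_2))
$$
is a continuum in $V'\cap J_P$. For every $s$, the $2^s$ continua $G_{k_1}\circ\dots\circ G_{k_s}(Y)$ are pairwise disjoint. Each of them contains two distinct iterated preimages of repelling periodic points, so two rays land on it. As noted after Theorem \ref{t:cuts}, this is enough.
\end{proof}

\section{Proof of the Main Theorem}\label{s:proof}

Now $P$ is again an arbitrary monic polynomial of degree $d>1$ with connected Julia set. For a closed arc $I\subset\R/\Z$, consider the sector
$$
S(I)=\psi_P(\{re^{2\pi i\ta}\mid 1<r\le2,\ \ta\in I\}).
$$
We first find a sector whose closure is separated from the early critical values. Then we pull it back.

\subsection{Separating a sector}

\begin{lem}\label{l:sep}
For every nonempty finite set $F\subset\C$, there are a non-degenerate arc $I$ and a Jordan domain $U\supset\ol{S(I)}$ disjoint from $F$.
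\end{lem}

\begin{proof}
By Theorem \ref{t:cuts}, there are $2|F|$ disjoint thick cuts. Each of them lies on one side of any other. So the chords of $\ol\disk$ that join the two arguments of each cut are pairwise disjoint. These chords divide $\disk$ into $2|F|+1$ regions. Each region is adjacent to an arc of the circle, and the adjacency graph of the regions is a tree. Color this tree properly in two colors. One color gives $|F|+1$ angles, none an endpoint of a chord, such that any two of them are separated by at least two chords.

Say that one of these angles $\ta$ is \emph{screened} from a point $z$ if $R_P(\ta)$ and $z$ lie on opposite sides of one of our cuts. Of any two of the angles, at least one is screened from $z$. Indeed, their rays are separated by two disjoint cuts, and one of these cuts misses $z$. Hence some angle $\ta$ is screened from every point of $F$.

Let $I$ be an arc around $\ta$ that contains no endpoints of the chords. Each $z\in F$ lies in a side of a cut that is disjoint from $S(I)$. This side is open, connected and unbounded. So $z$ is not in the hull of $\ol{S(I)}$. Take for $U$ a tight Jordan neighborhood of this hull.
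\end{proof}

\subsection{Counting the exceptional angles}
Apply Lemma \ref{l:sep} to $F=\Pi_4$. Write angles in base $d$, ignoring the countably many angles with two expansions. For a finite word $w$ of digits, let $[w]$ be the arc of angles whose expansion starts with $w$. After shrinking $I$, we may assume that $I=[u]$ for a nonempty word $u$. Set $X=\ol{S(I)}$.

For a word $w$ of length $n$, one component of $P^{-n}(S(I))$ is a sector over the arc $[wu]$. Let $W(w)$ be the pullback of $U$ of order $n$ that contains this sector. For a fixed $z\in S(I)$, different words of length $n$ give sectors that contain different points of $P^{-n}(z)$.

Call $v$ \emph{critical} if $W(v)$ is first critical. By Lemma \ref{l:pull}, there are at most $d^2$ critical words of each length, and none of length at most $4$. Hence
\begin{equation}\label{e:crit}
\sum_{v\ \mathrm{critical}}d^{-|v|}\le\frac14 .
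\end{equation}
If no suffix of $w$ is critical, then $W(w)$ is univalent.

Call $n$ a \emph{visit} of $\ta$ if $\si^n(\ta)\in I$. Let $w$ consist of the first $n$ digits of $\ta$. The visit is \emph{univalent} if $W(w)$ is univalent. In this case, $\imp(\ta)\subset g_{W(w)}(X)$.

Now suppose that $\imp(\ta)$ is not a point. There are three cases.

\emph{Case 1: $\ta$ has finitely many visits.}
The number of words of length $\ell$ that do not contain $u$ is $O(\gamma^\ell)$ for some $\gamma\in(1,d)$. So these angles form a set of dimension at most $s_0=\log\gamma/\log d<1$.

\emph{Case 2: $\ta$ has infinitely many univalent visits.}
Then, for infinitely many $n$, the first $n$ digits of $\ta$ form a word $w$ such that $W(w)$ is univalent and $\diam g_{W(w)}(X)>1/n$. By Lemma \ref{l:pull}(3), there are $O(n^2)$ such words of length $n$. So these angles form a set of dimension zero.

\emph{Case 3: $\ta$ has infinitely many visits, and none after a visit $n_0$ is univalent.}
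A \emph{block} is a concatenation $b=yv$, where $v$ is critical and $y$ may be empty, such that, for the angles in $[yvu]$, time $0$ is a visit and times $1,\dots,|y|$ are not.

Fix $v$, and let $B_\ell$ be the union of the arcs $[yvu]$ over all blocks $yv$ with $|y|=\ell$. For every $n$, the sets $\si^{-(n-\ell)}(B_\ell)$, $0\le\ell\le n$, are disjoint subsets of $\si^{-n}([vu])$. Indeed, on the $\ell$-th set, the last visit up to time $n$ is $n-\ell$. Since $\si$ preserves the Lebesgue measure, the measures of the sets $B_\ell$ add up to at most the length of $[vu]$. Sum over $v$, divide by the length of $I$, and use \eqref{e:crit}. We get
$$
\sum_bd^{-|b|}\le\frac14 .
$$
There are $O(\gamma^\ell)$ possible words $y$ of length $\ell$. So the series $\sum_bd^{-s|b|}$ converges for $s>s_0$ and is continuous there. Fix $s\in(s_0,1)$ for which its sum is at most $1/2$.

Let $n>n_0$ be a visit of $\ta$. The first $n$ digits of $\ta$ end with a critical word $v$. If $n-|v|\ge n_0$, let $n'\ge n_0$ be the last visit not exceeding $n-|v|$. The digits from place $n'+1$ to place $n$ form a block. If $n'>n_0$, repeat this with $n'$ in place of $n$. The process stops when it reaches $n_0$, or when $n-|v|<n_0$.

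Thus the first $n$ digits of $\ta$ consist of a word of length at most $n_0$, followed by at most one critical word, followed by blocks. Over all words $w$ of this form,
$$
\sum_wd^{-s|w|}\le d^{\,n_0+1}\Bigl(1+\sum_{v\ \mathrm{critical}}d^{-s|v|}\Bigr)\sum_{k\ge0}2^{-k}<\infty .
$$
The angle $\ta$ lies in infinitely many of the arcs $[w]$. So, for each $n_0$, these angles form a set of dimension at most $s$.

Since $s$ does not depend on $n_0$, the set of all angles with non-degenerate impression has Hausdorff dimension at most $s<1$. The Main Theorem is proved.\qed

\subsection{Proofs of the Corollaries}

\begin{proof}[Proof of Corollary \ref{c:dec}]
Take an angle whose impression is a point, and a short closed arc $I$ around it. Let $X_I$ be the set of all limit values of $\psi_P(re^{2\pi i\ta})$ as $r\to1$ with $\ta\in I$. This set is a nested intersection of continua, so it is a subcontinuum of $J_P$. Its diameter tends to zero with the length of $I$.

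For large $n$, we have $\si^n(I)=\R/\Z$, and hence $P^n(X_I)=J_P$. The map $P^n:J_P\to J_P$ is a local homeomorphism outside a finite set, and $J_P$ has no isolated points. By the Baire theorem, $X_I$ cannot be nowhere dense in $J_P$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:dwarf}]
If $z\in\imp(\ta)$, then either $\imp(\ta)$ is not a point, or $R_P(\ta)$ lands at $z$. Angles of the first kind form a null set by the Main Theorem. Angles of the second kind form a null set by the theorem of F. and M. Riesz.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:fib}]
By \cite[Corollary 1.1]{bhot}, the continuum $Y$ is homeomorphic to $K_Q$ for a polynomial $Q$ of degree greater than one. By invariance of domain, the homeomorphism takes $\bd(Y)$ onto $J_Q$. Apply Corollary \ref{c:dec} to $Q$.
\end{proof}

\end{document}
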